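\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Prob}{\mathbb P}
\newcommand{\cX}{\mathcal X}
\newcommand{\tu}{\tilde u}

\begin{document}

\title[Typical blow-up for a defocusing wave equation]
{Blow-up of typical large radial solutions of a defocusing wave equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $u$ be a real radial solution of $u_{tt}-\Delta u+f(u)=0$ in three space
dimensions with smooth compactly supported data, where $f$ is smooth and
$sf(s)\ge0$. We ask whether finite time blow-up for such an equation must be
confined to exceptional data, and we show that it need not be. Given any
probability measure on nonzero radial initial velocities, we construct a
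nonlinearity $f$ of polynomial growth for which blow-up has probability as close
to one as we wish. Moreover, a single $f$ produces blow-up for most large
multiples of almost every velocity. The potential of $f$ can be taken uniformly
close to $s^4/4$, or bounded.
\end{abstract}

\maketitle

\section{Introduction and main results}

We are concerned with the Cauchy problem
$$
\left\{
\begin{array}{ll}
u_{tt}-\Delta u+f(u)=0 & \mbox{ for } t>0,\ x\in\R^3,\\
u(0,\cdot)=u_0,\quad u_t(0,\cdot)=u_1, &
\end{array}
\right. \eqno{(W_f)}
$$
where $u$ is real valued, the data belong to the space $\cX$ of radial functions
in $C_c^\infty(\R^3)$, and the nonlinearity is defocusing:
\begin{equation}\label{sign}
f\in C^\infty(\R)\quad\mbox{and}\quad sf(s)\ge0\ \mbox{ for every } s\in\R.
\end{equation}

Problem $(W_f)$ has a unique smooth solution on a maximal interval $[0,T^\ast)$,
where $T^\ast=T^\ast(f;u_0,u_1)$. If $T^\ast<\infty$, the solution is unbounded
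and we say that it blows up (see \cite{So}). The potential $F(s)=\int_0^sf$ is
nonnegative, and the energy
$\int\big(\frac12u_t^2+\frac12|\nabla u|^2+F(u)\big)dx$ is conserved. Condition
(\ref{sign}) is enough for the existence of a global weak solution \cite{Str}.

Whether $T^\ast=\infty$ depends on the growth of $f$. For $f(s)=|s|^{p-1}s$,
global regularity is due to J\"orgens \cite{Jo} when $p<5$, and to Struwe
\cite{St} (radial data) and Grillakis \cite{Gr} when $p=5$. Tao \cite{T1}
extended the radial result to a logarithmically supercritical nonlinearity. In
the opposite direction, Tao \cite{T2} found blow-up for a defocusing system of
$40$ equations in $\R^3$, with a specially designed potential of any
supercritical degree. Shao, Wei and Zhang \cite{SWZ1} obtained complex valued
blow-up solutions for large powers in dimensions $d\ge4$. Real valued ones were
recently constructed by Cadiot, Ionescu and Palasek \cite{CIP}, for $p=3,5,7$ in
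dimensions $d\ge9,7,6$ respectively, and by Shao, Wei and Zhang \cite{SWZ2}.

These results lead to a second question: can a defocusing wave equation blow up
for a large set of data, or are the singular solutions always exceptional?

For the power nonlinearity the question is raised in \cite[Section 1.1]{SWZ1}.
There are reasons to expect that typical solutions are regular. The radial
computations of Strauss and V\'azquez \cite{SV} show no singularities, and at low
regularity randomizing the data removes the known pathologies almost surely
\cite{BT,OP}. For the defocusing Schr\"odinger equation, the blow-up of Merle,
Rapha\"el, Rodnianski and Szeftel \cite{MRRS} occurs on a set of finite
codimension, while an open set of blow-up data on the twelve-dimensional torus,
and hence blow-up with positive probability, is obtained in \cite{OA}. To our
knowledge no result of this kind is available for wave equations.

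We answer the question in the class (\ref{sign}), for radial data, by showing
that blow-up can be the typical behavior. This happens for perturbations of any
nonlinearity $f_0$ such that
\begin{equation}\label{f0}
f_0\mbox{ satisfies (\ref{sign})}\quad\mbox{and}\quad
\sum_{i=0}^3|f_0^{(i)}(s)|\le C_0(1+|s|)^q
\end{equation}
for some $C_0>0$ and some integer $q\ge1$. The perturbations $g$ satisfy
\begin{equation}\label{g}
\begin{array}{c}
g\mbox{ satisfies (\ref{sign})},\quad g=0\mbox{ near }0,\quad
\displaystyle\int_\R|g|\le\varepsilon,\\[2mm]
g\mbox{ and each of its derivatives grow at most polynomially.}
\end{array}
\end{equation}

\begin{theorem}\label{random}
Given an integer $q\ge1$ and $\varepsilon>0$, there is a random function $g$, all
of whose realizations satisfy (\ref{g}), with the following property. If $f_0$
satisfies (\ref{f0}), $u_0,u_1\in\cX$ and $u_1\not\equiv0$, then
$$
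\Prob\big(T^\ast(f_0+g;u_0,\lambda u_1)=\infty\big)\le\lambda^{-2}
\quad\mbox{ for every }\lambda\ge\lambda_0,
$$
where $\lambda_0$ depends only on $q$, $C_0$, $\varepsilon$, $u_0$ and $u_1$.
\end{theorem}

Note that the law of $g$ does not depend on the data. We may therefore move the
randomness to the data and fix the equation. In the next two statements $\cX$
carries the topology of uniform convergence of each derivative.

\begin{theorem}\label{large}
Assume that $f_0$ satisfies (\ref{f0}), that $\varepsilon>0$, and that $\mu$ is a
Borel probability measure on $\cX\times(\cX\setminus\{0\})$. Then there exists
$g$ satisfying (\ref{g}) such that, for $\mu$-almost every $(u_0,u_1)$, the set
$$
\{\lambda>0:\ T^\ast(f_0+g;u_0,\lambda u_1)=\infty\}
$$
has finite Lebesgue measure and contains only finitely many integers. In
particular
$$
\lim_{n\to\infty}\mu\{(u_0,u_1):\ T^\ast(f_0+g;u_0,nu_1)<\infty\}=1.
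$$
\end{theorem}

The measure is arbitrary. It may be Gaussian, or it may charge every point of a
countable dense set. No largeness of the data is needed if we adjust $g$ to their
size.

\begin{theorem}\label{any}
Assume that $f_0$ satisfies (\ref{f0}), that $\varepsilon>0$, and that $\mu$ is a
Borel probability measure on $\cX\setminus\{0\}$. Then there exists $g$ satisfying
(\ref{g}) such that
$$
\mu\{u_1:\ T^\ast(f_0+g;0,u_1)<\infty\}\ge1-\varepsilon.
$$
\end{theorem}

In general $1-\varepsilon$ cannot be replaced by $1$: if $f_0(s)=s^3$, small data
supported in a fixed ball give global solutions \cite{John}. Note also that the
potentials of $f_0+g$ and $f_0$ differ by at most $\varepsilon$. Thus the
potential is energy subcritical when $f_0(s)=s^3$, and it is bounded when $f_0=0$.
In particular, the growth condition on $f$ in J\"orgens' theorem cannot be
replaced by any growth condition on $F$.

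Our nonlinearities are neither monotone nor odd, and their exponent of growth is
large. We prove nothing about pure powers or nonradial data, and we do not show
that the set of blow-up data has interior points.

The plan of the proof comes from the work of Villegas \cite{V} on singular
extremal solutions of $-\Delta u=\lambda f(u)$. There the nonlinearity is an
unknown, built window by window. One window suffices to make the solution as
large as desired, and infinitely many of them, at rapidly separated scales, give
an unbounded solution along which $f'(u)$ oscillates strongly
\cite[Lemma 2.2 and Proposition 2.3]{V}. We follow this scheme, with finite speed
of propagation and the positivity of the wave kernel in place of the comparison
principle of \cite{V}. For wave systems, designing the nonlinearity and passing
the solution through a lacunary sequence of scales are ideas of Tao \cite{T2,T3},
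who prescribes one solution in advance.

What is new here is a window that amplifies solutions of which almost nothing is
known. It is a low and very steep step in the potential. A radial wave climbs the
step in some region and bounces off it farther out. The potential energy stored
on top of the step is then released into a thin incoming shell, much as in the
decay of a false vacuum \cite{Co}, and the shell focuses at the origin. For each
solution this works for most positions and heights of the step, so these are
chosen at random.

\section{Proof of the main results}

We begin with some standard facts (see \cite{So}). The condition $T^\ast>T$ is
open, and the solution on $[0,T]$ depends continuously on $f\in C^\infty(\R)$ and
on data supported in a fixed ball. Hence all the events below are Borel sets.

For $K>0$, we say that $u$ \emph{passes $K$ by time $T$} if $u>K$ at some point
with $t\le T$ and $t<T^\ast$. It \emph{passes $-K$} if $-u$ passes $K$. Let
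$u_{\rm lin}$ be the free wave with the same data. If $u$ does not pass $K$ by
time $T$, then $f(u)\le\max_{[0,K]}f$. Since the kernel in Kirchhoff's formula is
positive, it follows that $T^\ast>T$ and
\begin{equation}\label{kir}
-\|u_{\rm lin}\|_{L^\infty([0,T]\times\R^3)}-T^2\max_{[0,K]}f\le u\le K
\quad\mbox{ for }0\le t\le T.
\end{equation}
A symmetric statement holds for $-K$. The same formula gives $T^\ast=\infty$ when
$f$ is bounded. Moreover, if the energy is at most $E$ and $r=|x|$, then
\begin{equation}\label{radial}
r\,u(t,r)^2\le\int_r^\infty u_r(t,s)^2s^2\,ds\le E.
\end{equation}

On the quadrant $\{t\ge0,\ r\ge0\}$ we use the coordinates $a=t+r$ and $b=t-r$.
Thus $u_t=u_a+u_b$ and $u_r=u_a-u_b$, and for every constant $m$
\begin{equation}\label{null}
\big(r(u-m)\big)_{ab}=-\frac r4f(u).
\end{equation}
The past of a point $X=(a_X,b_X)$ is the part $J(X)$ of the quadrant where
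$a\le a_X$ and $b\le b_X$. It corresponds to a union of backward light cones in
$\R^{1+3}$, so smooth solutions are unique in $J(X)$.

Next we define the steps. Let $h_0(v)=\sin v$ on $[0,\pi]$ and $h_0=0$ elsewhere.
Fix a smooth $\zeta:\R\to[0,1]$ with $\zeta=0$ on $(-\infty,1/2]$ and $\zeta=1$ on
$[1,\infty)$. For $m>0$, $0<\omega\le1$ and $0<\delta\le1/4$, put
$$
h_\delta(v)=\zeta\Big(\frac v\delta\Big)\zeta\Big(\frac{\pi-v}\delta\Big)h_0(v),
\qquad
g_{m,\omega,\delta}(s)=\frac\omega\delta\,h_\delta\Big(\frac{s-m}\delta\Big).
$$
Then $g_{m,\omega,\delta}$ is smooth, nonnegative and supported in
$[m,m+\pi\delta]$, and
\begin{equation}\label{step}
|h_\delta-h_0|\le\delta,\qquad
\omega\le\int_\R g_{m,\omega,\delta}\le2\omega,\qquad
|g_{m,\omega,\delta}^{(i)}|\le C_i\,\delta^{-2i-1}\quad(i\ge0).
\end{equation}

\begin{proposition}\label{key}
There are absolute integers $A,B\ge2$ with the following property. Let $P\ge2$
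and $K\ge1$. Let $f$ have compact support and satisfy (\ref{sign}), and let
$u_0,u_1\in\cX$ be supported in $\{|x|\le P\}$, with $u_0\le K/4$ and energy at
most $E$. Assume that the solution $u$ of $(W_f)$ passes $K$ by time $T$, and that
$$
\|f\|_{C^3},\ \|u_0\|_{C^4},\ \|u_1\|_{C^3},\ K,\ T,\ E\ \le P.
$$
Choose $(\xi,\eta)$ uniformly at random in $[1/2,1]^2$ and set
$$
m=\xi K,\qquad\omega=\eta P^{-A},\qquad\delta=P^{-B},\qquad g=g_{m,\omega,\delta}.
$$
Then, with probability at least $1-1/P$, the solution $\tu$ of $(W_{f+g})$ with
the same data passes $-P$ by time $T+(8E+1)/K^2$.
\end{proposition}

\begin{proof}
Both $u$ and $\tu$ are global. In this proof $\phi\lesssim\psi$ means
$\phi\le P^C\psi$, where $C$ is an absolute constant \emph{independent of $B$}.
The symbols $\gtrsim$, $\approx$ and $O(\cdot)$ are used in the same sense. Since
$P\ge2$, numerical factors are absorbed by this notation. We fix $A$ in Step 3 and
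choose $B$ last. Put
$$
\rho=P^{-B/13},\qquad\mbox{so that }\ \delta=\rho^{13}.
$$
For large $B$, any fixed positive power of $\rho$ is smaller than each of the
finitely many quantities $\approx1$ that occur below. We use this without further
comment.

\medskip
\noindent\emph{Step 1. Bounds for $u$.}
Let $L=20P$ and extend $u$ evenly in $r$. On $[0,L]\times\R$ the function $w=ru$
satisfies $w_{tt}-w_{rr}=-rf(u)$ and vanishes for $|r|\ge P+L$. D'Alembert's
formula and the identity $u(t,r)=\int_0^1w_r(t,sr)\,ds$ give
$$
\|u\|_{C^i}\lesssim\|w\|_{C^{i+1}}\lesssim1+\|rf(u)\|_{C^i},\qquad0\le i\le3.
$$
The right-hand side is $O(1)$ for $i=0$. Suppose that this holds for $i-1$. In a
derivative of order $i$ of $rf(u)$, the only term involving a derivative of order
$i$ of $u$ is $f'(u)\,rD^iu$, and $rD^iu=D^iw+O(\|u\|_{C^{i-1}})=O(1)$. Hence it
holds for $i$. We can therefore fix $H\approx1$, $H\ge L$, which bounds all
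derivatives of $u$ with respect to $(a,b)$ of order at most three for
$0\le t\le L$.

\medskip
\noindent\emph{Step 2. Choice of $m$.}
For $K/3\le s\le K$ let $\beta(s)$ be the least value of $b$ on the set
$\{u\ge s\}$. By hypothesis and (\ref{radial}), the minimum exists and
$-9P\le\beta(s)\le T$. The function $\beta$ is nondecreasing. Put
$$
\theta=\frac1{16PH^2},\qquad\ell=2H\theta^2,\qquad\sigma=\frac{\theta^2}{16H^2}.
$$
We have $\int_{K/2}^K(\beta(m)-\beta(m-\ell))\,dm\le\ell L$. By Chebyshev's
inequality,
\begin{equation}\label{good}
\beta(m)-\beta(m-\ell)<\theta/2
\end{equation}
outside a set of levels $m$ of measure at most $2\ell L/\theta\le1/(4P)$, hence of
probability at most $1/(2P)$. Fix $m$ satisfying (\ref{good}) and consider the
nonempty compact set
$$
\Sigma=\{u\ge m,\ b\le\beta(m)+\sigma\}.
$$
On $\Sigma$ we have $r\le4E/K^2$ and $a\le T+\sigma+8E/K^2\le L/2$. Since
$u_0\le K/4$ and $|u_t|\le2H$, we also have $t\ge1/(8H)\ge\theta$. We claim that
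\begin{equation}\label{sigma}
u_b\ge\theta,\qquad u_a\le\theta/2,\qquad r\ge\theta/(8H)\qquad\mbox{on }\Sigma.
\end{equation}
Let $(a,b)\in\Sigma$. If $u_b<\theta$ there, then
$u(a,b-\theta)\ge m-\theta^2-H\theta^2/2\ge m-\ell$. Thus
$\beta(m-\ell)\le\beta(m)+\sigma-\theta$, contrary to (\ref{good}). If
$u_a>\theta/2$, then
$$
u\Big(a+\frac\theta{2H},\,b-2\sigma\Big)\ge m+\frac{\theta^2}{8H}-2H\sigma=m,
$$
which is impossible because $b-2\sigma<\beta(m)$. Finally,
$\theta/2\le|u_r|\le4Hr$, since $u_r$ vanishes at $r=0$. This proves
(\ref{sigma}).

\medskip
\noindent\emph{Step 3. A spacelike arc, and the choice of $\omega$.}
Let $\tau=\sigma/(2L)$, and let $X_1=(a_1,b_1)$ minimize $b+\tau a$ on $\Sigma$.
Then $b_1\le\beta(m)+\sigma/2$, and $X_1$ is interior to the quadrant. It follows
that $u=m$ and $u_a=\tau u_b$ at $X_1$. Follow the level curve $b=\gamma(a)$ of
$u$ from $X_1$ in the direction of increasing $a$, as long as $u_a>0$. Since
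$\gamma'=-u_a/u_b<0$, the curve stays in $\Sigma$. By (\ref{sigma}) it continues
up to a first value $a_2\le L$ at which $u_a=0$. Call this arc $\Gamma$. We claim
that
\begin{equation}\label{past}
u\le m,\ \mbox{ and therefore }\ \tu=u,\ \mbox{ in }J(X)\ \mbox{ for every }X\in\Gamma.
\end{equation}
Suppose that $u>m$ at some $(a,b)\in J(X)$. This point lies in $\Sigma$. If
$a\le a_1$, then $b+\tau a\le b_1+\tau a_1$, and a small decrease of $b$
contradicts the choice of $X_1$. If $a>a_1$, then $b\le\gamma(a)$. As $u_b>0$ on
$\Sigma$, the function $u$ increases from $(a,b)$ to $(a,\gamma(a))$, where it
equals $m$. This is again a contradiction. Hence $g(u)=0$ in $J(X)$, and
(\ref{past}) follows by uniqueness.

Define $Q(a)=(u_au_b)(a,\gamma(a))$ for $a_1\le a\le a_2$. Then
$$
Q(a_1)\ge\tau\theta^2,\qquad Q(a_2)=0,\qquad|Q'|+|Q''|\lesssim1.
$$
Fix $A$ so that $P^{-A}\le\tau\theta^2/2$ for every $P\ge2$, and put
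$\theta_1=P^{-A}/(4PL)$. The image under $Q$ of the set $\{|Q'|\le\theta_1\}$ has
measure at most $\theta_1L$. Hence $\omega$ lies outside this image, except with
probability at most $1/(2P)$. Fix such an $\omega$. We shall prove that the
conclusion holds for this pair $(m,\omega)$.

Let $a_0$ be the first point where $Q=\omega$. Then $Q'(a_0)<-\theta_1$, and the
distances from $a_0$ to $a_1$ and to $a_2$ are $\gtrsim1$. Consequently, for
$|a-a_0|\le2\rho$,
\begin{equation}\label{arc}
u_a,\ u_b,\ r,\ t\approx1\ \mbox{ at }(a,\gamma(a)),\qquad
-\gamma'(a)\approx1,\qquad-Q'(a)\approx1.
\end{equation}

\medskip
\noindent\emph{Step 4. Crossing the step.}
Put $z=r(\tu-m)$. By (\ref{null}),
\begin{equation}\label{z}
z_{ab}=-\frac r4\big(f(\tu)+g(\tu)\big).
\end{equation}
Since $g\ge0$ and $|f|\le P$, we have
\begin{equation}\label{mono}
z_a(a,b_+)\le z_a(a,b_-)+O(b_+-b_-)\qquad\mbox{for }-a\le b_-\le b_+\le a\le L.
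\end{equation}
In particular, by (\ref{past}),
\begin{equation}\label{upper}
z_a(a,b)\lesssim1\qquad\mbox{for }|a-a_0|\le\rho,\quad\gamma(a)\le b\le a.
\end{equation}
Set
$$
d=\rho^{3/2},\qquad R=5\log(1/\rho),\qquad
\gamma^+(a)=\gamma(a)+\frac{\delta R}{u_b(a,\gamma(a))}.
$$
Then $-(\gamma^+)'\approx1$ for $|a-a_0|\le\rho$. We claim that at the point
$(a,\gamma^+(a))$
\begin{align}
&\tu>m+\pi\delta,\quad z\lesssim\delta R,\quad
\rho^{3/4}\lesssim z_a\lesssim\rho^{1/2}
&&\mbox{if }\ a_0-\rho\le a\le a_0-d,\label{trans}\\
&-z_a\gtrsim1&&\mbox{if }\ a_0+d\le a\le a_0+\rho.\label{refl}
\end{align}

Fix $a$ with $d\le|a-a_0|\le\rho$. Let $\alpha_1$, $\alpha_2$, $\bar r$ be the
values of $u_a$, $u_b$, $r$ at $(a,\gamma(a))$, and let $\nu=(\omega/Q(a))^{1/2}$.
By (\ref{arc}), $\nu^2\le2$, the number $1-\nu^2$ has the sign of $a_0-a$, and
\begin{equation}\label{nu}
|1-\nu^2|\approx|a-a_0|,\qquad\mbox{so that }\ |1-\nu^2|\ge\rho^2.
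\end{equation}
On the triangle $\mathcal T=\{x\le0,\ y\le R,\ x+y\ge-1\}$ define
$$
v(x,y)=\frac1{\delta\bar r}\,
z\Big(a+\frac{\delta x}{\alpha_1},\ \gamma(a)+\frac{\delta y}{\alpha_2}\Big).
$$
There $r/\bar r=1+O(\delta R)$. Since $h_0$ is $1$-Lipschitz and has compact
support, (\ref{z}) and (\ref{step}) give
$$
v_{xy}=-\frac{r}{4Q(a)\bar r}
\Big(\delta f(\tu)+\omega h_\delta\Big(\frac{\bar r}rv\Big)\Big)
=-\frac{\nu^2}4h_0(v)+O(\delta R).
$$
On the side $x+y=-1$, Taylor's formula gives $(u-m)/\delta=-1+O(\delta R^2)<0$.
Since $u_b>0$ near $\Gamma$, this side lies strictly below $\Gamma$, where $\tu=u$
by (\ref{past}). Thus on this side
$$
v=-1+O(\delta R^2),\qquad v_x=1+O(\delta R),\qquad v_y=1+O(\delta R).
$$
Let $V$ solve $V''=-\frac{\nu^2}4h_0(V)$ with $V(s)=s$ for $s\le0$, and put
$e=v-V(x+y)$. Then $|e_{xy}|\le\frac12|e|+O(\delta R)$. Denote by $N(s)$ the
maximum of $|e|+|e_x|+|e_y|$ on $\mathcal T\cap\{x+y=s\}$. Integration along lines
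parallel to the axes gives $N(s)\le O(\delta R^2)+2\int_{-1}^sN$. By Gronwall's
lemma $N(R)\lesssim\delta R^2\exp(2R)=\rho^3R^2$, and so
\begin{equation}\label{error}
|v(0,R)-V(R)|+|v_x(0,R)-V'(R)|\le\rho^2.
\end{equation}

While $0\le V\le\pi$ we have $(V')^2=1-\nu^2\sin^2(V/2)$. Recall that
$$
\mathbf K(k):=\int_0^{\pi/2}\frac{d\varphi}{\sqrt{1-k^2\sin^2\varphi}}
\le\frac12\log\frac1{1-k^2}+C,\qquad0\le k<1.
$$
If $\nu<1$, then $V$ reaches $\pi$ at time $S=2\mathbf K(\nu)$ and afterwards has
constant slope $\kappa=\sqrt{1-\nu^2}$. If $\nu>1$, then $V$ returns to $0$ at
time $S=4\mathbf K(1/\nu)/\nu$ and afterwards has slope $-1$. In both cases
(\ref{nu}) gives $S\le4\log(1/\rho)+C\le R-1$.

The point $(0,R)$ corresponds to $(a,\gamma^+(a))$. There
$z=\delta\bar rv$, $z_a=\alpha_1\bar rv_x$ and $r\le\bar r$. If $a<a_0$, then
$\pi+\kappa\le V(R)\le R$ and $V'(R)=\kappa\approx|a-a_0|^{1/2}$, so
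(\ref{error}) yields (\ref{trans}). If $a>a_0$, then $V'(R)=-1$, and
(\ref{error}) yields (\ref{refl}).

\medskip
\noindent\emph{Step 5. Release of the potential energy.}
Put $a'=a_0-d$ and
$$
I=[b',b'']=[\gamma^+(a'),\,\gamma^+(a_0-\rho)],\qquad\mbox{so that }\ |I|\approx\rho.
$$
We first show that $\tu>m+\pi\delta$ in
$$
\mathcal R=\{a_0-\rho\le a\le a',\ \gamma^+(a)\le b\le b''\}.
$$
Otherwise, take a point $X\in\mathcal R$ where this fails and $t$ is least. At all
earlier points of $\mathcal R$ we have $g(\tu)=0$. By (\ref{z}) and
(\ref{trans}), at those points
\begin{equation}\label{slow}
\rho^{3/4}\lesssim z_a\lesssim\rho^{1/2},
\end{equation}
because $f$ changes $z_a$ by only $O(\rho)$. Hence $z-\pi\delta r$ increases along
the segment $b=\mbox{const}$ that joins the graph of $\gamma^+$ to $X$. It is
positive on that graph, and we have a contradiction. Thus (\ref{slow}) holds
throughout $\mathcal R$. Integrating it in $a$, we obtain
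\begin{equation}\label{top}
\tu>m+\pi\delta\quad\mbox{ and }\quad z\lesssim d\qquad\mbox{on }\{a'\}\times I.
\end{equation}

Let $b\in I$. By (\ref{upper}), $z_a(a,b)\lesssim1$ for $|a-a_0|\le d$. By
(\ref{refl}) and (\ref{mono}), $-z_a(a,b)\gtrsim1$ for $a_0+d\le a\le a_0+\rho$.
Combining these with (\ref{top}), we find $a''\in(a_0+d,a_0+\rho)$ such that
\begin{equation}\label{bottom}
a''-a'\lesssim d\qquad\mbox{and}\qquad\tu\le m\ \mbox{ on }\{a''\}\times I.
\end{equation}

Let $G(s)=\int_{-\infty}^sg$. Multiplying (\ref{z}) by
$2z_a=2r\tu_a+(\tu-m)$, we get
\begin{equation}\label{flux}
\big(z_a^2\big)_b+\Big(\frac{r^2}2G(\tu)\Big)_a
=\frac r2G(\tu)-\frac r4(\tu-m)g(\tu)-\frac r2z_af(\tu).
\end{equation}
Put $Z=\max_{a'\le a\le a''}|z_a(a,b'')|$. By (\ref{mono}) and (\ref{upper}),
$|z_a|\le Z+O(1)$ in the rectangle $[a',a'']\times I$. Since $0\le G\le2\omega$
and $0\le(s-m)g(s)\le\pi\omega$, the right-hand side of (\ref{flux}) is $O(1+Z)$
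there. By (\ref{top}), (\ref{bottom}) and (\ref{step}), we have $G(\tu)\ge\omega$
on the side $a=a'$ and $G(\tu)=0$ on the side $a=a''$. Integrating (\ref{flux})
over the rectangle therefore gives
$$
\rho\lesssim\int_I\frac{r^2}2G(\tu(a',b))\,db
\le\int_{a'}^{a''}z_a(a,b'')^2\,da+O\big(d\rho(1+Z)\big)\lesssim d\,(1+Z)^2.
$$
Hence $Z\gtrsim\rho^{-1/4}$. In view of (\ref{upper}), this means that
$z_a(a_\ast,b'')=-Z$ for some $a_\ast\in[a',a'']$.

Finally, we follow the line $a=a_\ast$ to the axis $r=0$, where $z_a=(\tu-m)/2$.
By (\ref{mono}), the value of $\tu$ at time $t=a_\ast$ and $x=0$ is at most
$-2Z+O(1)$. This is less than $-P$ if $B$ is large. Since
$$
a_\ast\le a_0+\rho\le T+8E/K^2+\sigma+\rho\le T+(8E+1)/K^2,
$$
the proposition is proved.
\end{proof}

The next lemma starts the induction. It involves only the integral of $f$, so it
is insensitive to the steepness of the steps.

\begin{lemma}\label{start}
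Let $u_0,u_1\in\cX$, with $u_1(r_0)>0$ for some $r_0>0$. There exists $\lambda_1$,
depending only on $u_0$ and $u_1$, with the following property. If $f$ satisfies
(\ref{sign}) and
$$
\lambda\ge\lambda_1,\qquad\|u_0\|_\infty<K\le\sqrt\lambda,\qquad
\int_{-K}^K|f|\le\lambda,
$$
then the solution with data $(u_0,\lambda u_1)$ passes $K$ by time $1$.
\end{lemma}

\begin{proof}
Suppose not. Then $u$ is smooth and $u\le K$ for $0\le t\le1$. Choose
$0<t_0<\min\{1,r_0\}$ and $c>0$ such that $ru_1\ge8c$ for $|r-r_0|\le t_0$. Let
$D=\{0\le t\le t_0-|r-r_0|\}$ and $w=ru$. Note that $ru_a=w_a-u/2$ and
$ru_b=w_b+u/2$. If $\lambda$ is large, then $w_a,w_b\ge3c\lambda$ and
$ru_a,ru_b\ge2c\lambda$ on the base of $D$.

Assume that $ru_a,ru_b\ge c\lambda$ in $D\cap\{t\le t_1\}$. In this region $u$
increases along both families of characteristics, so $|u|\le K$. Using $u$ as the
variable of integration, we see that the integral of $r|f(u)|$ along a
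characteristic is at most $C\lambda^{-1}\int_{-K}^K|f|\le C$, where $C$ depends
only on $c$ and $r_0$. By (\ref{null}), $w_a,w_b\ge3c\lambda-C$. Hence
$ru_a,ru_b\ge2c\lambda$ in the same region if $\lambda$ is large. By continuity
these inequalities hold in all of $D$. Then
$u(t_0,r_0)\ge-K+4ct_0\lambda/r_0>K$, a contradiction.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{random}.}
Let $A,B$ be given by Proposition \ref{key}, and put $M=q(q+B+10)+7B+2$. Given
$K_1\ge4$, define
$$
K_{j+1}=K_j^M,\qquad P_j=K_{j+4},\qquad e_j=(-1)^j.
$$
Take $K_1$ so large that $2\sum_jP_j^{-A}\le\varepsilon$. Let $(\xi_j,\eta_j)$,
$j\ge1$, be independent and uniformly distributed in $[1/2,1]^2$. Set
$m_j=\xi_jK_j$, $\omega_j=\eta_jP_j^{-A}$, $\delta_j=P_j^{-B}$ and
$$
g_j(s)=e_j\,g_{m_j,\omega_j,\delta_j}(e_js),\qquad g=\sum_{j\ge1}g_j.
$$
The support of $g_j$ lies in $\{K_j/2\le|s|\le2K_j\}$, and these sets are
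disjoint. By (\ref{step}), $\int|g|\le\varepsilon$ and
$|g^{(i)}(s)|\le C_i|2s|^{(2i+1)BM^4}$. Thus $g$ satisfies (\ref{g}). We write
$f_j=f_0+g_1+\dots+g_j$.

Now fix the data, and choose $r_0>0$ with $u_1(r_0)\ne0$. For large $\lambda$
there is an index $j_0$ such that $e_{j_0}$ is the sign of $u_1(r_0)$ and
$$
K_{j_0+1}\le\lambda<K_{j_0+3}.
$$
Since $j_0\to\infty$ as $\lambda\to\infty$, we may assume that
$|u_0|\le K_{j_0}/4$. For each nonlinearity $f_j$, the energy of
$(u_0,\lambda u_1)$ is at most $E=C\lambda^2$. Here and below $C$ depends only on
$q$, $C_0$, $\varepsilon$, $u_0$ and $u_1$. Define
$$
T_{j_0}=1,\qquad T_{j+1}=T_j+\frac{8E+1}{K_j^2},\qquad
T_\infty=\lim_{j\to\infty}T_j\le8E+2.
$$
For $j\ge j_0$, let $\mathcal A_j$ be the event that the solution of
$(W_{f_{j-1}})$ with data $(u_0,\lambda u_1)$ passes $e_jK_j$ by time $T_j$. This
event depends only on the first $j-1$ pairs $(\xi_i,\eta_i)$.

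Since $K_{j_0}\le\lambda^{1/M}$ and $M\ge q+2$, the integral of $|f_{j_0-1}|$ over
$[-K_{j_0},K_{j_0}]$ is at most $\lambda$ when $\lambda$ is large. By Lemma
\ref{start}, applied to $e_{j_0}u$, the event $\mathcal A_{j_0}$ always occurs. We
claim that
\begin{equation}\label{ind}
\Prob(\mathcal A_j\setminus\mathcal A_{j+1})\le1/P_j\qquad\mbox{for every }j\ge j_0.
\end{equation}

Fix the first $j-1$ pairs so that $\mathcal A_j$ occurs. Replacing $u$ by $-u$ and
$f(s)$ by $-f(-s)$ if necessary, we may assume that $e_j=1$. Put
$Y=K_{j+3}>\lambda$, so that $P_j=Y^M$ and $P_i\le Y$ for $i<j$. If $\lambda$ is
large, then
$$
E,\,T_\infty\le Y^3,\qquad|u_{\rm lin}|\le Y^5\ \mbox{ for }t\le T_\infty,\qquad
\max_{|s|\le K_{j+1}}|f_{j-1}(s)|\le Y^{q+1}+Y^B.
$$
Let $\Lambda=Y^{q+B+10}$ and $\bar f(s)=\chi(s/\Lambda)f_{j-1}(s)$, where
$\chi:\R\to[0,1]$ is a fixed smooth function, equal to $1$ on $[-1,1]$ and
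supported in $[-2,2]$. By (\ref{f0}) and (\ref{step}),
$$
\|\bar f\|_{C^3}\le C(\Lambda^q+Y^{7B})\le P_j.
$$
The solution of $(W_{\bar f})$ passes $K_j$ by time $T_j$. Otherwise, by
(\ref{kir}), it would take values in $[-\Lambda,K_j]$ up to time $T_j$. It would
then solve $(W_{f_{j-1}})$ up to that time, contrary to $\mathcal A_j$. So
Proposition \ref{key} applies to $\bar f$, with $P=P_j$, $K=K_j$ and $T=T_j$.

Suppose that $\mathcal A_{j+1}$ fails. Since $f_j=f_{j-1}$ on $(-\infty,0]$, the
symmetric form of (\ref{kir}) shows that the solution of $(W_{f_j})$ takes values
in $[-K_{j+1},\Lambda]$ up to time $T_{j+1}$. It therefore coincides up to that
time with the solution of $(W_{\bar f+g_j})$, which consequently does not pass
$-P_j$ by time $T_{j+1}$. By Proposition \ref{key}, the pairs $(\xi_j,\eta_j)$ for
which this happens have probability at most $1/P_j$. This proves (\ref{ind}).

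It follows that all the events $\mathcal A_j$, $j\ge j_0$, occur outside a set of
probability at most
$$
\sum_{j\ge j_0}\frac1{P_j}\le\frac2{K_{j_0+4}}\le2\lambda^{-M}\le\lambda^{-2}.
$$
Suppose that they all occur and that $T^\ast(f_0+g;u_0,\lambda u_1)>T_\infty$.
Then the solution of $(W_{f_0+g})$ is bounded for $t\le T_\infty$. For large $j$
its absolute value is less than $K_j/2$, so it also solves $(W_{f_{j-1}})$ up to
time $T_\infty$. This contradicts $\mathcal A_j$. Hence
$T^\ast\le T_\infty<\infty$. \qed

\medskip
\noindent\textbf{Proof of Theorem \ref{large}.}
Let $g$ be the random function of Theorem \ref{random}, and fix $(u_0,u_1)$. The
set of $\lambda>0$ with $T^\ast(f_0+g;u_0,\lambda u_1)=\infty$ has expected
measure at most $\lambda_0+\int_{\lambda_0}^\infty\lambda^{-2}d\lambda<\infty$. In
the same way, the expected number of integers in it is finite. So both quantities
are finite almost surely. By Fubini's theorem, for almost every realization of $g$
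they are finite for $\mu$-almost every $(u_0,u_1)$. We take one such realization.
The last assertion follows by dominated convergence. \qed

\medskip
\noindent\textbf{Proof of Theorem \ref{any}.}
For integers $n\ge1$ put $f_{0,n}(s)=nf_0(s/n)$. Since $f_0(0)=0$, these functions
satisfy (\ref{f0}) with exponent $q+1$ and constant $2C_0$, for every $n$. Let $g$
be the random function given by Theorem \ref{random} for $q+1$ and $\varepsilon$.
Then $g^{[n]}(s)=g(ns)/n$ also satisfies (\ref{g}). Multiplying the solution by
$n$, we see that
$$
T^\ast(f_0+g^{[n]};0,u_1)=T^\ast(f_{0,n}+g;0,nu_1).
$$
For each $u_1\not\equiv0$, Theorem \ref{random} shows that the probability that
this time is infinite tends to zero as $n\to\infty$. By dominated convergence and
Fubini's theorem, the expectation of
$$
\mu\{u_1:\ T^\ast(f_0+g^{[n]};0,u_1)=\infty\}
$$
is less than $\varepsilon$ for large $n$. Some realization of $g^{[n]}$ therefore
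has the required property. \qed

\end{document}
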